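\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{ex}[subsubsection]{Example}

\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cU{\mathcal{U}}
\newcommand\bM{\mathbf{M}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\pH}{{}^p\mathcal{H}}
\newcommand{\ssupp}{\mathit{ss}}
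\newcommand{\red}{\mathrm{red}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Nov}{\mathrm{Nov}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Chow}{\operatorname{Chow}}
\newcommand{\RHom}{\operatorname{RHom}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Deformation invariance of Donaldson--Thomas cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Betti numbers of the Donaldson--Thomas perverse sheaf, on a fine projective moduli space of sheaves on a Calabi--Yau threefold, are deformation invariant once the sheaf is twisted by the generic rank one local system coming from the intermediate Jacobian. The same holds for the two-variable refinement of the Gopakumar--Vafa invariants. The proof applies Nadler's microlocal criterion for commuting nearby cycles at each of finitely many scales.
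\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Thomas~\cite{T} attached an integer to a compact moduli space $M$ of stable sheaves on a Calabi--Yau threefold, and showed that it does not change when the threefold is deformed. By work of Behrend~\cite{Be}, Brav--Bussi--Dupont--Joyce--Szendr\H{o}i~\cite{BBDJS} and Kiem--Li~\cite{KL}, this integer is the Euler characteristic of a perverse sheaf $\phi_M$ glued from vanishing cycles. A survey can be found in~\cite{Sz}.

The cohomology of $\phi_M$ jumps in families, and it has remained a problem to refine the invariants of a compact threefold without losing deformation invariance. The $K$-theoretic refinement of Nekrasov--Okounkov~\cite{NO} needs a torus action scaling the volume form, which a compact threefold does not have. See \cite{HKK, HKKW} for the problem as it appears in physics. Maulik--Toda~\cite[\S1.6]{MT} likewise ask for a mechanism of deformation invariance for their Gopakumar--Vafa invariants, which depend on more than the Euler characteristic of $\phi_M$. In this paper we show that the jumping of Betti numbers is entirely due to the intermediate Jacobian, and that a twist of coefficients removes it.

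Locally, a family of moduli spaces is the critical locus of a family of functions $F_s$. One would like the vanishing cycles of $F$ to commute with the nearby cycles of $s$. Nadler~\cite{N}, building on work of L\^e and Sabbah~\cite{Sa}, showed that such functors commute when the limit of the relative singular support is isotropic and a non-characteristic condition holds. His argument is that an isotropic set has no radial covectors on small spheres, so that one Milnor ball serves for all nearby parameters. The pair $(s,F)$ usually fails this criterion. We will see that the failure is confined to finitely many scales $|F-b(s)|\sim |s|^a$. Between two consecutive scales the criterion holds and the sheaves agree. Across a scale the sheaf changes, but its twisted cohomology does not.

The closest earlier result that we know is the comparison of Kontsevich--Soibelman~\cite{KoS2} between the twisted cohomology of a compact complex manifold and the vanishing cycles of a closed holomorphic one-form $\alpha$. This is the case $F_s=s\int\alpha$, and our treatment of a single scale is a sheaf-theoretic form of their argument with thimbles. Our gluing follows the isotopy argument of~\cite{BBDJS}. The role of exactness in families of shifted symplectic structures was brought out by Park~\cite{P}, and relative versions of $\phi_M$ for exact families are constructed in~\cite{KKPS}.

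We first state the result for abstract families, and then for Calabi--Yau threefolds.

\subsection{Main result}\label{s:intro main}

Let $D\subset\CC$ be an open disk with coordinate $s$, and let $k$ be any field. Let $\Lambda$ be a free abelian group of finite rank, and write $k(\Lambda)$ for the fraction field of its group algebra. A $\Lambda$-covering $\wt M\to M$ determines a rank one local system $\ell$ of $k(\Lambda)$-vector spaces on $M$, which we call its \emph{generic local system}.

Here is the basic case of our result. The general form is Theorem~\ref{thm:main}, and the terms are defined just below.

\begin{theorem}\label{thm:intro}
Let $M\to D$ be a proper, oriented family of d-critical loci, and let $\ell$ be the generic local system of its period covering. Then for every $j$, the number
$$
\dim_{k(\Lambda)} H^j(M_s,\phi_{M_s}\otimes\ell)
$$
is independent of $s\in D$.
\end{theorem}

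Let $M\to D$ be a map of complex analytic spaces. A \emph{chart} consists of a holomorphic submersion $\cU\to D$, a holomorphic function $F$ on $\cU$, and an isomorphism over $D$ of an open subset of $M$ with the relative critical locus of $F$. The ideal $I$ of this locus is generated by the derivatives of $F$ along the fibers. Two charts $(\cU,F)$, $(\cU',F')$ are \emph{compatible} if, near each point of their overlap,
$$
F'\circ\theta-F\in I^2
$$
for a map $\theta:\cU\to\cU'$ over $D$ extending the identity of $M$. By Taylor's formula, the choice of $\theta$ does not matter.

\begin{defn}\label{def:family}
A \emph{family of d-critical loci} is a map $M\to D$ together with a $\Lambda$-covering $\wt M\to M$, called the \emph{period covering}, a homomorphism $\varpi:\Lambda\to\cO(D)$, and an atlas of pairwise compatible charts on $\wt M$. We require that if $(\cU,F)$ is a chart of the atlas on $R\subset\wt M$, then $(\cU,F+\varpi(\lambda))$ is a chart of the atlas on $\lambda R$.
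\end{defn}

Each fiber $M_s$ is then a d-critical locus in the sense of Joyce~\cite{J}. Orientations and the sheaves $\phi_{M_s}$ are recalled in \S\ref{s:charts}. We do not assume that $M\to D$ is flat, or that it has a global chart.

\begin{remark}
When $\Lambda=0$, the theorem says that the untwisted Betti numbers are constant. For finite $M\to D$ this is the conservation of the Milnor number. The same example shows that the Hodge numbers of vanishing cohomology need not be constant.
\end{remark}

The twist cannot be omitted.

\begin{ex}\label{ex:curve}
Let $C$ be a smooth projective curve of genus $g\geq1$ with a non-zero holomorphic one-form $\alpha$. Put $F=s\int\alpha$ on the universal abelian cover of $C\times D$. Then $M_0=C$, while $M_s$ is the zero scheme of $\alpha$ for $s\neq0$. The Betti numbers of $\phi_{M_s}$ in degrees $-1,0,1$ are $(1,2g,1)$ for $s=0$ and $(0,2g-2,0)$ otherwise. After twisting by $\ell$ they are $(0,2g-2,0)$ for all $s$.

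This is the familiar model for the rulings of a ruled surface over $C$ in a Calabi--Yau threefold, which break up into $2g-2$ isolated curves under deformation.
\end{ex}

\subsection{Application}\label{s:apps}

Let $X\to S$ be a smooth projective family of threefolds over a smooth affine curve, with $H^1(X_s,\cO)=0$ and a nowhere vanishing relative three-form $\Omega$. Let $M$ be an open subspace of the relative moduli space of perfect complexes $E$ with $\Ext^{<0}(E,E)=0$ and $\Ext^0(E,E)=\CC$. Assume that $M$ is projective over $S$, and that it is \emph{fine} in the following sense: there is a perfect complex $G$ on $X$ with $\chi(X_s,E\otimes G)=1$ for all $E$ in $M$.

This covers stable sheaves in a coprime class, for instance one-dimensional stable sheaves with $\chi=1$. It also covers Hilbert schemes of curves and moduli of stable pairs, where $G$ is the structure sheaf of a section, which exists \'etale locally on $S$.

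Restrict to any disk $D\subset S$, and set $\Lambda=H^3(X_s,\ZZ)/\text{torsion}$. The K\"unneth component
$$
\rho\in H^1(M,\Lambda)
$$
of the second Chern class of the universal complex is the topological Abel--Jacobi class. Let $\ell$ be the generic local system of the corresponding covering. Fix an orientation, that is, a square root of $\det\RHom(E,E)$ on $M^\red$. Orientations are constructed in \cite{NO, JU}, and an orientation of one fiber extends uniquely to a neighborhood of that fiber.

\begin{theorem}\label{thm:cy}
The numbers $b_j=\dim_{k(\Lambda)}H^j(M_s,\phi_{M_s}\otimes\ell)$ are independent of $s$.
\end{theorem}

Thus $\sum_j b_jy^j$ is a deformation invariant Laurent polynomial with non-negative coefficients, whose value at $y=-1$ is the Donaldson--Thomas invariant. For many threefolds no twist is needed.

\begin{cor}\label{cor:cy}
\begin{enumerate}
\item We have $\dim_kH^j(M_s,\phi_{M_s})\geq b_j$ for all $s$ and $j$.
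\item Equality holds if $H^3(X_s,\QQ)$ has no non-zero Hodge substructure inside $H^{2,1}\oplus H^{1,2}$, as is the case for a very general quintic. So any two such fibers have the same untwisted Betti numbers.
\item If $b_j\neq0$, then every $M_s$ is nonempty of dimension at least $|j|$.
\end{enumerate}
\end{cor}

Now let $M$ parametrize one-dimensional stable sheaves with $\chi=1$ in a curve class $\beta$, and let $\pi$ be the map to the Chow variety.

\begin{theorem}\label{thm:gv}
For all $i,j$, the number
$$
h^{i,j}=\dim_{k(\Lambda)}H^j\big(\Chow_\beta(X_s),\pH^i\pi_*(\phi_{M_s}\otimes\ell)\big)
$$
is independent of $s$.
\end{theorem}

The indices $i$ and $j$ correspond to the left and right spins of Gopakumar--Vafa. The invariants of~\cite{MT} retain only $\sum_j(-1)^jh^{i,j}$. The theorem says that, with generic coefficients, one need not sum over the right spin.

\section{Preliminaries}

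\subsection{Sheaves}

All functors are derived. Constructible means complex analytically constructible with finite-dimensional stalks, unless we say subanalytically constructible. For a complex-valued function $g$, we set
$$
\phi_g\cF=(\Gamma_{\{\Re g\geq0\}}\cF)|_{g=0}.
$$
For a sheaf on a space over $D$, we set $\psi\cF=(j_*j^*\cF)|_{s=0}$, where $j$ is the inclusion of the locus $s\in\RR_{>0}$. On constructible complexes, and for holomorphic $g$, these are the usual vanishing and nearby cycles. In particular, $\phi_g$ and $\psi[-1]$ are exact for the perverse t-structure, and they commute with proper pushforward. We refer to~\cite{KS, Sch} for such facts.

We will compare functors by pushing forward from small balls. Fix a parameter space $T$. By a \emph{base operation} $\Theta$ we mean a functor from sheaves on $U\times T$ to sheaves on $U$, given for all $U$ by one formula composed of pullbacks, pushforwards and sections with support in the parameter variables, cones, and filtered colimits. It commutes with open restriction and with proper pushforward in $U$.

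\begin{lemma}\label{l:stalk}
Let $U$ be a manifold, $B_\epsilon$ the open ball of radius $\epsilon$ around $x\in U$, and $\cG$ a sheaf on $U\times T$. Let $\cP_\epsilon$ be the pushforward to $T$ of $\cG|_{\ol B_\epsilon\times T}$. Then, naturally in the base operation $\Theta$,
$$
\Theta(\cG)_x\simeq\varinjlim_{\epsilon\to0}\Theta(\cP_\epsilon).
$$
\end{lemma}

\begin{proof}
We have $\Theta(\cP_\epsilon)\simeq\Gamma(\ol B_\epsilon,\Theta(\cG|_{\ol B_\epsilon\times T}))$. For $\epsilon'>\epsilon$, restriction gives maps $\Gamma(B_{\epsilon'},\Theta\cG)\to\Theta(\cP_\epsilon)\to\Gamma(B_\epsilon,\Theta\cG)$. So the two direct systems are interleaved.
\end{proof}

\subsection{Microlocal geometry}

We write $\ssupp(\cF)$ for the singular support, and use three known facts.

\subsubsection{Limits over a curve}\label{sss:limit}
Let $L\subset T^*(U\times D)$ be a closed conic complex analytic Lagrangian. Project it to $T^*U\times D$ and take the closure. Then each fiber over $D$ is isotropic, and so lies in the union of the conormal bundles of a stratification of $U$. This is a form of Thom's condition for functions; see \cite{BMM} and \cite[\S4.1]{N}.

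\subsubsection{Radial covectors}\label{sss:radial}
Let $L\subset T^*U$ be closed, conic, subanalytic and isotropic, and let $x\in U$. For all small $\epsilon>0$, no non-zero conormal to the sphere $\partial B_\epsilon$ lies in $L$. This follows from curve selection \cite[Proposition 8.3.12]{KS}, and is the key step in the proof of \cite[Theorem 4.2.1]{N}.

\subsubsection{Non-proper pushforward}\label{sss:tamarkin}
Let $V$ be a Euclidean space, $T$ a manifold, and $\cF$ a bounded complex on $V\times T$. Write covectors as $(\xi,\tau)$. If $|\tau|\leq C|\xi|$ on $\ssupp(\cF)$ for a constant $C$, then the pushforward of $\cF$ to $T$ with proper supports is locally constant. This is a case of Tamarkin's estimate \cite[Theorem 1.16]{GS}.

\subsection{Critical charts}\label{s:charts}

Derivatives, Hessians and Jacobians are taken along the fibers of $\cU\to D$. An \emph{isomorphism} of charts is a biholomorphism over $D$ which matches the functions and restricts to the identity of $M$. The next lemma is a version with parameters of results in \cite{J} and \cite[\S3]{BBDJS}.

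\begin{lemma}\label{l:charts}
\begin{enumerate}
\item Two compatible charts of the same dimension are isomorphic near any point $x$ of their overlap.
\item The Jacobian determinant of an automorphism is $\pm1$ at each point of $M$. If it is $1$ at $x$, then near $x$ the automorphism is isotopic to the identity through automorphisms.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Moser's method in the following form. Let $G=\sum g_{ij}\,\partial_iF\,\partial_jF$, with $g$ symmetric, and suppose that the Hessian of $G$ vanishes at $x$. If $H$ is the Hessian of $F$ at $x$, this says $Hg(x)H=0$. We have $\nabla(F+\mu G)=J_\mu\nabla F$, where $J_\mu(x)=1+2\mu Hg(x)$ is unipotent. The vector field $-(J_\mu^{T})^{-1}g\nabla F$ has coefficients in $I$, and sends $F+\mu G$ to $-G$. Its flow over $\mu\in[0,1]$ is a biholomorphism $\beta$ near $x$, equal to the identity on $M$, with $(F+G)\circ\beta=F$. It depends smoothly on $g$, and is the identity when $g=0$.

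By the Morse lemma with parameters, any chart has the form $F=F_1(y,s)+\sum z_i^2$ near $x$, where the Hessian of $F_1$ vanishes at $x$. The number of variables $y$ is the embedding dimension of the fiber of $M$ at $x$.

(1) We may therefore assume that both Hessians vanish at $x$. Then $\theta$ is a local biholomorphism, and Moser's method applies to $G=F'\circ\theta-F$.

(2) Let $\alpha$ be an automorphism. At a point of $M$, its derivative is the identity on the kernel of the Hessian and is orthogonal on the quotient. This gives the first assertion. The special orthogonal group in the variables $z$ is connected and acts by automorphisms, so we may assume that $d\alpha_x-1$ has image in $\ker H$.

In coordinates, put $\alpha_\nu=(1-\nu)\,\mathrm{id}+\nu\alpha$. It is the identity on $M$, and its derivative at $x$ is unipotent and preserves $H$. So $F\circ\alpha_\nu-F$ lies in $I^2$, has vanishing Hessian at $x$, and is zero for $\nu=0,1$. It can thus be written as $G$ above, with $g$ divisible by $\nu(1-\nu)$. Moser's method gives $\beta_\nu$ with $\beta_0=\beta_1=\mathrm{id}$, and $\alpha_\nu\circ\beta_\nu$ is the required isotopy.
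\end{proof}

\subsubsection{Orientations}
Let $M\to D$ be a proper family of d-critical loci. After shrinking $D$ and adding squares of new variables, we may use only charts of a fixed relative dimension $n$ whose function has a summand $z^2$ in a separate variable. We do so from now on.

By Lemma~\ref{l:charts}, the bundles $K_{\cU/D}^{\otimes2}$ glue to a line bundle $K$ on $M^\red$. On each fiber it is the canonical bundle of \cite[Theorem 2.28]{J}. An \emph{orientation} is a square root $K^{1/2}$. An \emph{oriented chart} is a chart with an isomorphism $K^{1/2}\simeq K_{\cU/D}$ over $M^\red$ whose square is the given one. An isomorphism of oriented charts is \emph{positive} if it respects these isomorphisms. Using the reflection $z\mapsto-z$, we see that positive isomorphisms exist near every point of every overlap.

\subsubsection{Gluing}\label{sss:glue}
Below we attach perverse sheaves to each chart by applying operations in the variables $(s,t)$ to the constant sheaf on the graph $\{t=F\}$. Suppose that such a sheaf $\cF$ is supported over $M$. An isotopy of automorphisms fixes the support pointwise, so it induces an automorphism of the pullback of $\cF$ to the product of the support with $[0,1]$. This pullback functor is fully faithful, so the two ends of the isotopy act on $\cF$ in the same way.

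By Lemma~\ref{l:charts}, all positive isomorphisms between two oriented charts therefore induce the same isomorphism of sheaves. These isomorphisms satisfy the cocycle condition. Since perverse sheaves form a stack, the sheaves $\cF$ glue, and so do natural isomorphisms between two such constructions.

On a single fiber, gluing the sheaves $\bigoplus_c\phi_{F_s-c}\,k[n]$ in this way gives the perverse sheaf $\phi_{M_s}$ of \cite[Theorem 6.9]{BBDJS}.

\section{Vanishing cycles along affine lines}

This section treats a single scale. We attach two sheaves to a sheaf on a bundle of affine lines, and show that they have the same twisted Betti numbers.

\subsection{Two functors}

Let $Y$ be a complex analytic space. Let $q:A\to Y$ be a bundle which is locally $Y\times\CC$, with a coordinate $t$ defined up to adding a constant. Call a complex $Q$ on $A$ \emph{tame} if its extension by zero to the associated $\PP^1$-bundle is constructible. For tame $Q$, set
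$$
\phi Q=\bigoplus_{c\in\CC}\phi_{t-c}Q,\qquad
\Phi Q=\varinjlim_{R\to\infty}q_*\Gamma_{\{\Re t\geq-R\}}Q.
$$
The sum is finite locally on $Y$. Neither formula depends on the choice of $t$, so they define complexes on $A$ and $Y$ respectively. We also use the projector
$$
\Pi Q=\Cone(q^*q_*Q\to Q),
$$
which is familiar from the theory of exponential Hodge structures~\cite{KoS1}.

\begin{lemma}\label{l:exact}
The functors $\phi,\Phi,\Pi$ are t-exact on tame complexes and commute with proper pushforward in $Y$. We have $\phi\Pi\simeq\phi$ and $\Phi\Pi\simeq\Phi$. Replacing $t$ by $e^{i\vartheta}t$ changes $\phi$ and $\Phi$ only by isomorphisms.
\end{lemma}

\begin{proof}
Let $Q$ be perverse. By Artin vanishing, $q_*Q$ lies in perverse degrees $-1,0$, so $q^*q_*Q$ lies in degrees $0,1$. The map $\pH^0(q^*q_*Q)\to Q$ is injective \cite[\S4.2.6]{BBD}. Hence $\Pi Q$ is perverse.

Both $\phi$ and $\Phi$ kill pullbacks from $Y$, so they are unchanged by $\Pi$. Since $q_*\Pi Q=0$, we obtain
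$$
\Phi Q\simeq\varinjlim_R q_*(\Pi Q|_{\Re t<-R})[-1].
$$
This is the shifted nearby cycles of $\Pi Q$ at $t=\infty$. So it is t-exact and, like $\phi$, independent of the direction of the half-plane. Compatibility with proper pushforward is base change.
\end{proof}

\subsection{Morse--Novikov theory}

Let $G\subset\CC$ be a finitely generated subgroup, and $\wt Y\to Y$ a $G$-covering with generic local system $\ell_G$. Let $A=(\wt Y\times\CC)/G$, where $\gamma(y,t)=(\gamma y,t+\gamma)$.

\begin{prop}\label{p:novikov}
Let $Q$ be a tame complex on $A$, supported over a compact analytic subset of $Y$. Then for all $j$,
$$
\dim_{k(G)}H^j(Y,\Phi Q\otimes\ell_G)=\dim_kH^j(A,\phi Q).
$$
\end{prop}

\begin{proof}
We may assume that $Y$ is compact. Let $Q'$ be the Verdier dual of $Q$, pulled back to $\wt Y\times\CC$, and let $\cP=t_!Q'$, a complex on $\CC$.

\emph{Step 1: the critical set.}
Embed $Y$ locally in a complex manifold, and write covectors as $\xi\,dy+\tau\,dt$. Since $\ssupp(Q')$ is isotropic, we have $dt=-\xi\,dy$ along any arc in $\ssupp(Q')\cap\{\tau=1\}$. Hence $t$ is bounded along a subanalytic arc in this set on which $y$ converges and $\xi$ is bounded. By tameness and curve selection, the part of $\ssupp(Q')$ where $\tau=1$ and $|\xi|\leq1$ is proper over $\wt Y$.

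Let $\Sigma\subset\wt Y\times\CC$ be the analytic set of points at which $dt\in\ssupp(Q')$. It follows that $\Sigma/G$ is compact, that $t$ is locally constant on $\Sigma$, and that
\begin{equation}\label{eq:speed}
|\tau|\leq C|\xi|\quad\text{on }\ssupp(Q')
\end{equation}
outside any given $G$-invariant neighborhood of $\Sigma$. Each connected component $Z$ of $\Sigma$ lies in a level $t=c_Z$. So $G$ permutes the components freely, with finitely many orbits, and each of them is compact.

The set of values $c_Z$ is countable, though it may be dense. By Lemma~\ref{l:exact}, we may rotate $t$ so that $\Re$ is injective on $G$ and distinct values $c_Z$ have distinct imaginary parts.

\emph{Step 2: the local form of $\cP$.}
Embed $Y$ smoothly in $\RR^m\times(G\otimes\RR)/G$, so that the map to the torus classifies the covering. Then $\wt Y$ is closed in the vector space $V=\RR^m\times(G\otimes\RR)$, and \eqref{eq:speed} still holds for $Q'$ viewed on $V\times\CC$.

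For each $Z$, choose equivariantly a small compact neighborhood $N_Z\subset V$ of its projection, with smooth boundary. By \S\ref{sss:limit} and Sard's theorem, we can arrange that no non-zero conormal to $\partial N_Z$ is a limit of components $\xi$ of covectors in $\ssupp(Q')$ as $t\to c_Z$. For small $\delta>0$, the sets $N_Z\times\{|t-c_Z|\leq4\delta\}$ are then disjoint, and each meets $\Sigma$ only in $Z$. Moreover, along $\partial N_Z\times\{|t-c_Z|\leq4\delta\}$, a covector of $\ssupp(Q')$ with $\xi$ conormal to $\partial N_Z$ has $\xi=0$, and hence $\tau=0$.

By \cite[Proposition 5.4.8]{KS}, cutting $Q'$ along this boundary creates no covectors with $\xi=0$ and $\tau\neq0$. So the pushforward $\cP_Z$ of $Q'|_{N_Z\times\CC}$ is locally constant on $0<|t-c_Z|<4\delta$. Its vanishing cycles at $c_Z$ are
$$
V_Z=\Gamma(Z,\phi Q')\simeq\Gamma(Z,\phi Q)^\vee.
$$
By compactness, \eqref{eq:speed} also holds on these boundaries for the sheaf obtained by removing $N_Z$ and extending by zero. Hence by \S\ref{sss:tamarkin}, over any disk $|t-t_0|<\delta$, the restriction map
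\begin{equation}\label{eq:local form}
\cP\longrightarrow\bigoplus_{|c_Z-t_0|<2\delta}\cP_Z
\end{equation}
has a locally constant cone.

\emph{Step 3: there is no cancellation.}
For $r<r'\leq\infty$ and $v\in\RR$, set
\begin{align*}
H^j[r,r')&=H^j_c(\{r\leq\Re t<r'\},\cP),\\
H^j_v[r,r')&=H^j_c(\{r\leq\Re t<r',\ \Im t=v\},\cP).
\end{align*}
Recall that a constant sheaf on a half-open interval has no compactly supported cohomology. By \eqref{eq:local form}, the restriction of $\cP$ to a horizontal line is locally constant away from at most one point. It follows that $H^j_v[r,r')$ is the sum of the $H^j(V_Z)$ with $c_Z$ on the given segment.

Suppose $r'-r\leq\delta$. Then \eqref{eq:local form} shows that the pushforward $\Im_!$ of $\cP$ from the strip is locally a direct sum of skyscrapers. So restriction to horizontal lines gives
\begin{equation}\label{eq:thin}
H^j[r,r')\simeq\bigoplus_vH^j_v[r,r')\simeq\bigoplus_{r\leq\Re c_Z<r'}H^j(V_Z).
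\end{equation}

For any $r<r'<r''$, consider the part
\begin{equation}\label{eq:ses}
H^j[r',r'')\longrightarrow H^j[r,r'')\longrightarrow H^j[r,r')
\end{equation}
of the long exact sequence. Its analogue on each horizontal line is short exact. Suppose that $H^*\to\prod_vH^*_v$ is injective for the two outer intervals. Then the first map of \eqref{eq:ses} is injective for all $j$, so \eqref{eq:ses} is short exact, and $H^*\to\prod_vH^*_v$ is injective for the middle interval too. Starting from \eqref{eq:thin}, we conclude by induction that \eqref{eq:ses} is short exact for all finite $r''$. Passing to the colimit gives the case $r''=\infty$.

\emph{Step 4: completion.}
Let $\Nov$ be the ring of series $\sum_{\gamma\in G}a_\gamma[\gamma]$ which, for each $r$, have finitely many terms with $\Re\gamma\geq r$. It is a complete valued field containing $k(G)$, in which $k[G]$ is dense. We compute the topological $k[G]$-module
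$$
\widehat H^j=\varprojlim_{r\to-\infty}H^j[r,\infty)
$$
in two ways.

Choose one $Z$ in each orbit, and a basis of $H^j(V_Z)$. Put $r_\pm=\Re c_Z\pm\delta/2$. By \eqref{eq:thin}, each basis vector defines an element of $H^j[r_-,r_+)\subset H^j[r_-,\infty)$, and by Step 3 this lifts to $\widehat H^j$. The lifts define a continuous map $\Nov^{d}\to\widehat H^j$, where $d=\dim H^{-j}(A,\phi Q)$. Filter both sides by strips of width $\delta/2$. The filtrations are complete and exhaustive, and by \eqref{eq:thin} the map is an isomorphism on graded pieces. So $\widehat H^j\simeq\Nov^d$.

On the other hand, cover $Y$ by finitely many small subanalytic open sets. For a lift $O\subset\wt Y$ of one of their intersections, put
$$
W_r(O)=\Gamma_c(O\times\{\Re t\geq r\},Q')\simeq\Gamma_{\{\Re t\geq r\}}(O\times\CC,Q)^\vee.
$$
This is the compactly supported cohomology of $[r,\infty)$ with coefficients in a complex on $\RR$ with finite-dimensional stalks and finitely many singular points. So it is zero for $r\gg0$, and has a constant value $W(O)$ for $r\ll0$. The \v{C}ech complex formed from the $W(O)$, over all lifts, is a perfect complex $W$ of $k[G]$-modules. By the definition of $\Phi$ and the compactness of $Y$, the complex $W\otimes k(G)$ is dual to $\Gamma(Y,\Phi Q\otimes\ell_G)$, up to the automorphism $\gamma\mapsto-\gamma$ of the field.

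In the \v{C}ech complex for $\Gamma_c(\{\Re t\geq r\},\cP)$, the translates of $O$ contribute $\bigoplus_\gamma W_{r-\Re\gamma}(O)$. As an inverse system in $r$, this is interleaved with $\bigoplus_{\Re\gamma\geq r}W(O)$, whose limit is $W(O)\otimes_k\Nov$. The transition maps defining $\widehat H^j$ are surjective by Step 3, so
$$
\widehat H^j\simeq H^j(W\otimes_{k[G]}\Nov).
$$
The limit topology is the usual one, since linear maps of finite-dimensional $\Nov$-vector spaces are strict. A continuous $k[G]$-linear isomorphism is $\Nov$-linear, so comparing the two computations proves the proposition.
\end{proof}

\begin{cor}\label{cor:novikov}
Let $\wt Y\to Y$ be a $\Lambda$-covering with generic local system $\ell$, let $w:\Lambda\to\CC$ be a homomorphism, and let $A=(\wt Y\times\CC)/\Lambda$. For $Q$ as in the proposition,
$$
\dim_{k(\Lambda)}H^j(Y,\Phi Q\otimes\ell)=\dim_{k(\Lambda)}H^j(A,\phi Q\otimes q^*\ell).
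$$
\end{cor}

\begin{proof}
Apply the proposition over the field $k(\Lambda)$ to $Q\otimes q^*\ell$, with $G=w(\Lambda)$. The local system $\ell\otimes\ell_G$ is obtained from $\ell$ by the field extension $k(\Lambda)\to k(\Lambda)(G)$ sending $[\lambda]$ to $[\lambda][w(\lambda)]$. Since $\Phi Q$ is defined over $k$, the extra twist does not change dimensions.
\end{proof}

\section{Microlocal comparison}

We first work in one chart, where we verify Nadler's criterion and deduce isomorphisms between consecutive scales. We then glue these isomorphisms and prove the theorems.

\subsection{The Thom condition}

Let $F$ be the function of a chart $U\times D$. We shrink $U$ and $D$ freely around a given point of $U\times\{0\}$.

\subsubsection{Prepared charts}
On an irreducible component of the relative critical locus which is not contained in $\{s=0\}$, the function $F$ is locally constant along the fibers of $s$. By Remmert's rank theorem, the image of such a germ under $(s,F)$ is a curve. So after a base change $s\mapsto s^e$, we have:
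\begin{itemize}
\item[(P1)] There are distinct $b_1,\dots,b_m\in\CC\{s\}$ such that, for $s\neq0$, every critical value of $F_s$ is one of the $b_i(s)$.
\end{itemize}
Let $C\subset\PP T^*U\times D$ be the closure of the set of points $(x,[d_xF_s],s)$ with $d_xF_s\neq0$. It is irreducible of dimension $n+1$. Call the irreducible components of $\{s=0\}$ in the normalization of $C$ the \emph{vertical divisors}. We may assume there are finitely many. Taking $e$ divisible by their multiplicities, we also have:
\begin{itemize}
\item[(P2)] The function $s$ vanishes to order one along every vertical divisor.
\end{itemize}
We call a chart \emph{prepared} if it satisfies (P1) and (P2). This is preserved by further base change, and by adding a function of $s$ to $F$. Assume from now on that the chart is prepared.

\begin{defn}
Let $a\geq0$ be an integer and $b\in\CC\{s\}$. The pair $(a,b)$ is \emph{essential} if $b\equiv b_i$ modulo $s^{a+1}$ for some $i$, or if $\ord_E(F-b)>a$ for some vertical divisor $E$.
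\end{defn}

For each $a$, the essential $b$ form finitely many classes modulo $s^{a+1}$, at most one for each $i$ and each $E$. Near a general point of $E$, we can expand $F=\sum s^if_i(y)$ in coordinates $(s,y)$. Some $f_i$ is non-constant, because $F$ is not a function of $s$ alone. So $\ord_E(F-b)$ is bounded independently of $b$. Hence for large $a$, the essential classes are just those of $b_1,\dots,b_m$, and these classes are distinct.

\begin{prop}\label{p:thom}
Fix $(a,b)$ and $x\in U$. For every small $\epsilon>0$ there is $\delta>0$ such that the map
$$
\ol B_\epsilon\times D^\times\longrightarrow D^\times\times\CC,\qquad
(x',s)\longmapsto(s,t)=\Big(s,\frac{F(x',s)-b(s)}{s^a}\Big)
$$
is a fiber bundle over each of the following regions:
\begin{enumerate}
\item $\{|s|/\delta<|t|<\delta\}$, in all cases;
\item $\{|s|<\delta,\ |t|<\delta\}$, if $(a,b)$ is not essential;
\item $\{|s|<\delta,\ 0<|t|<\delta\}$, if $b=b_i$ and $a$ is large.
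\end{enumerate}
\end{prop}

\begin{proof}
The critical values in the coordinate $t$ are $(b_i-b)/s^a$. Each is either $O(s)$ or bounded away from zero. So region (1) contains none of them when $\delta$ is small. The same is true of regions (2) and (3) by their hypotheses. By Ehresmann's theorem, it remains to show that the smooth level sets over these regions are transverse to $\partial B_\epsilon$.

Regard $t=(F-b)/s^a$ as a meromorphic function on $C$. Put $u=s/t$ in case (1), and $u=s$ in cases (2) and (3). In each case the region lies in $\{|u|,|t|<\delta\}$. Let $\wt C\subset C\times\CC^2$ be the closure of the graph of $(u,t)$, and let $L\subset\PP T^*U$ be its fiber over the origin. Then $L$ contains all limits of conormals to the level sets as $(u,t)\to0$. We claim that $L$ is isotropic. This is the Thom condition of~\cite{N} in the coordinates $(u,t)$.

First, $\dim L\leq n-1$. Otherwise $L$ contains a component of $C\cap\{s=0\}$. Meromorphic functions on a normal space have no indeterminacy at general points of a divisor, so $u$ and $t$ would both vanish along some vertical divisor $E$. In case (1), this contradicts $\ord_Eu+\ord_Et=\ord_Es=1$. In cases (2) and (3), it contradicts $\ord_E(F-b)\leq a$.

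Since $\dim\wt C=n+1$, the map $\wt C\to\CC^2$ is equidimensional near $L$, hence open there. Choose a line through the origin whose punctured germ avoids $\{s=0\}$ and the critical values. By openness, $L$ is the limit of the fibers of $\wt C$ over this punctured line. These fibers are the conormal bundles of a one-parameter family of smooth hypersurfaces. So $L$ is isotropic by \S\ref{sss:limit}.

By \S\ref{sss:radial}, for small $\epsilon$ no conormal to $\partial B_\epsilon$ lies in $L$. Since the sphere is compact, the same holds for the fibers of $\wt C$ over all small $(u,t)$. This is the required transversality.
\end{proof}

\subsection{Commuting nearby cycles}

Let $\cG_{a,b}$ be the sheaf $k[n]$ on the graph
$$
\{t=(F-b)/s^a\}\subset U\times D^\times\times\CC.
$$
The closure of this graph in $U\times D\times\PP^1$ is analytic. So we obtain a tame perverse sheaf on $U\times\CC$ and a perverse sheaf on $U$,
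$$
Q_{a,b}=\psi\,\cG_{a,b},\qquad P_{a,b}=\phi_tQ_{a,b}.
$$
Adding $s^a\beta(s)$ to $b$ amounts to the coordinate change $t\mapsto t-\beta(s)$. Hence these sheaves depend canonically only on $b$ modulo $s^{a+1}$, and
\begin{equation}\label{eq:children}
\phi_{t-c}Q_{a,b}\simeq P_{a,b+cs^a}.
\end{equation}
For $a=0$ and a constant $c$, we have $P_{0,c}=\phi_{F_0-c}\,k[n]$.

For $a\geq1$, the sheaf $\Pi Q_{a,b}$ is supported on $M_0\times\CC$. Indeed, near a point outside $M_0$ we may use $F-b$ as a coordinate, and then $Q_{a,b}$ is the sheaf $k[n]$ on $\{F_0=b(0)\}\times\CC$.

\begin{prop}\label{p:commute}
The following hold, naturally with respect to isomorphisms of charts.
\begin{enumerate}
\item $P_{a,b}\simeq\Phi Q_{a+1,b}$, compatibly with changes of $b$ modulo $s^{a+1}$.
\item If $(a,b)$ is not essential, then $\Pi Q_{a+1,b}=0$ and $P_{a,b}=0$.
\item For large $a$, we have $P_{a,b_i}\simeq\psi\,\phi_{F-b_i}k[n]$.
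\end{enumerate}
\end{prop}

\begin{proof}
Restrict to real $s>0$, and write $\cG=\cG_{a,b}$. The sheaf $\cG_{a+1,b}$ is the pullback of $\cG$ under $(s,t)\mapsto(s,st)$. For $R\geq0$, put
$$
T_R=(\psi\,\Gamma_{\{\Re t\geq-Rs\}}\cG)|_{t=0}.
$$
The sheaf in parentheses is supported in $\{\Re t\geq0\}$ and maps to $Q_{a,b}$. This gives a map $T_R\to P_{a,b}$. Pullback along $(s,t)\mapsto(s,st)$ gives a map $T_R\to q_*\Gamma_{\{\Re t\geq-R\}}Q_{a+1,b}$. Restriction to $t=0$ gives a map $T_0\to\psi\phi_t\cG$. So we have natural diagrams
\begin{equation}\label{eq:zigzag}
P_{a,b}\longleftarrow\varinjlim_RT_R\longrightarrow\Phi Q_{a+1,b},
\qquad
P_{a,b}\longleftarrow T_0\longrightarrow\psi\phi_t\cG.
\end{equation}
A change of $b$ modulo $s^{a+1}$ replaces the sets $\{\Re t\geq-Rs\}$ by a cofinal family, so it respects the first diagram.

All terms are base operations applied to $\cG$, as is the restriction of $\Pi Q_{a+1,b}$ to any value of $t$. By Lemma~\ref{l:stalk}, we may check isomorphisms and vanishing after replacing $\cG$ by its pushforward $\cP$ from a small closed ball. This sheaf in the variables $(s,t)$ is subanalytically constructible up to $s=0$, and it is locally constant on the regions of Proposition~\ref{p:thom}.

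(1) For $s/\delta<r'<r<\delta$, consider
$$
\Gamma_{\{\Re t\geq-r'\}}(\{|t|<r\},\cP|_s).
$$
By local constancy on the annulus, the natural maps which change $r$ or $r'$ are isomorphisms. By constructibility, the result is locally constant in $s$ for small $s$. The three terms of the first diagram are this complex for $s$ small and, respectively, for $r,r'$ fixed; for $r$ fixed and $r'=Rs$; and for $r=R's$ and $r'=Rs$, where $R'>R>1/\delta$. The arrows are the maps which change $r'$ and $r$. So they are isomorphisms.

(2) Here $\cP$ is constant on $\{0<s<\delta,\ |t|<\delta\}$. So its rescaled limit is constant on $\CC$, and is killed by $\Pi$. The vanishing of $P_{a,b}$ follows from (1).

(3) After shrinking $\delta$, the sheaf $\cP$ is locally constant on the two strata $t=0$ and $t\neq0$ of $\{0<s<\delta,\ |t|<\delta\}$. So it is pulled back from the disk, and both arrows of the second diagram are isomorphisms.

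It remains to identify $\phi_t\cG$. For small $s\neq0$, the function $s$ is a submersion on the strata of a Whitney stratification of $\{F=b_i\}$. Vanishing cycles commute with restriction to transverse submanifolds \cite{BMM, Sch}. Hence $\phi_{F-b_i}k[n]$ restricts to $\phi_t\cG$ over the ray $s>0$, and
\begin{equation}\label{eq:generic}
(\phi_{F-b_i}k[n])|_{U\times\{s\}}\simeq\phi_{F_s-b_i(s)}k[n]
\end{equation}
for all small $s\neq0$.
\end{proof}

\subsection{Main result}

Taking $B=M^\red$ in the following statement gives Theorem~\ref{thm:intro}.

\begin{theorem}\label{thm:main}
Let $M\to D$ be a proper, oriented family of d-critical loci, with generic local system $\ell$. Let $\pi:M^\red\to B$ be a holomorphic map of complex analytic spaces over $D$, such that the period covering is trivial on each fiber of $\pi$. Then for all $i,j$, the number
$$
h^{i,j}(s)=\dim_{k(\Lambda)}H^j\big(B_s,\pH^i\pi_*(\phi_{M_s}\otimes\ell)\big)
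$$
is independent of $s\in D$.
\end{theorem}

\begin{proof}
Finite pushforward is t-exact, so we may replace $B$ by the Stein factorization of $\pi$. Then $B$ is proper over $D$, and $\wt M$ is pulled back from a $\Lambda$-covering $\wt B\to B$.

Any point of $D$ can serve as the origin, so it suffices to show $h^{i,j}(0)=h^{i,j}(s)$ for small $s\neq0$. For this we may shrink $D$ and make a ramified base change. By properness, we may thus assume that $\wt M$ is covered by the $\Lambda$-translates of finitely many oriented, prepared charts, and that this cover is locally finite.

Let $\mathsf B_a$ be the set of polynomials in $s$ of degree at most $a$, with the discrete topology. For $b\in\mathsf B_a$, the sheaves $P_{a,b}$ and $\Pi Q_{a+1,b}$ are supported over $M_0$. By \S\ref{sss:glue}, they glue to perverse sheaves on $\wt M_0$ and $\wt M_0\times\CC$. The isomorphisms of \eqref{eq:children} and Proposition~\ref{p:commute}(1) glue as well. Apply $\pH^i\pi_*$, and collect all $b$. We obtain perverse sheaves on $\wt B_0\times\mathsf B_a$ and $\wt B_0\times\mathsf B_a\times\CC$.

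Let $\lambda\in\Lambda$ act on $\mathsf B_a$ by adding the truncation of $\varpi(\lambda)$, and on $\CC$ by adding the coefficient of $s^{a+1}$ in $\varpi(\lambda)$. By Definition~\ref{def:family}, our sheaves are equivariant. So they descend to sheaves $\mathsf P_a$ and $\mathsf Q_{a+1}$ on
$$
Y_a=(\wt B_0\times\mathsf B_a)/\Lambda,\qquad
A_a=(\wt B_0\times\mathsf B_a\times\CC)/\Lambda
$$
respectively. The space $Y_a$ is a covering of $B_0$. By Proposition~\ref{p:commute}(2), both sheaves are supported over finitely many of its sheets locally on $B_0$, hence over a compact analytic subset. Put
$$
h_a=\dim_{k(\Lambda)}H^j(Y_a,\mathsf P_a\otimes\ell).
$$
Since $\bigoplus_cP_{0,c}$ glues to $\phi_{M_0}$, we have $h_0=h^{i,j}(0)$.

By Lemma~\ref{l:exact}, the functors $\Phi$ and $\phi$ commute with $\pH^i\pi_*$. So Proposition~\ref{p:commute}(1) gives $\Phi\mathsf Q_{a+1}\simeq\mathsf P_a$. By \eqref{eq:children}, the sheaf $\phi\mathsf Q_{a+1}$ is the pushforward of $\mathsf P_{a+1}$ along the continuous bijection $Y_{a+1}\to A_a$. Corollary~\ref{cor:novikov} now gives
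$$
h_a=h_{a+1}\qquad\text{for all }a\geq0.
$$

Finally, over $D^\times$ the sums of the sheaves $\phi_{F-b}\,k[n]$, with $b$ running over the series in (P1), glue by \S\ref{sss:glue} to a complex $\phi_{M/D}$ on $M\setminus M_0$. By \eqref{eq:generic}, it restricts to $\phi_{M_s}$ for small $s\neq0$. Take $a$ so large that Proposition~\ref{p:commute}(3) applies in every chart, and that distinct series from (P1) in overlapping charts stay distinct modulo $s^{a+1}$. Up to translation there are finitely many such conditions. Parts (2) and (3) of that proposition then give
$$
\bigoplus_{b\in\mathsf B_a}P_{a,b}\simeq\psi\,\phi_{M/D},
$$
equivariantly on $\wt M_0$. Put $\cF=\pH^{i+1}(\pi_*\phi_{M/D})[-1]$. Since $\psi[-1]$ is t-exact and commutes with proper pushforward, we get
$$
h_a=\dim H^j(B_0,\psi\cF\otimes\ell)=\dim H^j(B_s,\cF\otimes\ell)
$$
for small $s\neq0$. For such $s$, the fiber $B_s$ is transverse to a Whitney stratification adapted to $\pi_*\phi_{M/D}$. So $\cF|_{B_s}\simeq\pH^i\pi_*\phi_{M_s}$, and $h_a=h^{i,j}(s)$.
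\end{proof}

\subsection{Calabi--Yau version}

We return to the setting of \S\ref{s:apps}. What remains is to identify the periods of the moduli space with those of the volume form.

\begin{prop}\label{p:moduli}
Over $D$, the space $M$ is a family of d-critical loci with period covering given by $\rho$, and with
$$
\varpi(\lambda)(s)=\kappa\int_{X_s}\lambda\cup\Omega_s
$$
for a universal constant $\kappa$. On each fiber it induces the d-critical structure of \cite{BBJ, BBBJ}, and its canonical bundle is $\det\RHom(E,E)$.
\end{prop}

\begin{proof}
We follow the proof of the Darboux theorem in \cite{BBJ, BBBJ}. As observed in~\cite{P}, the new issue in a family is exactness.

Let $\bM\to S$ be the derived scheme of complexes $E$ in $M$ with a trivialization of $\det\Gamma(E\otimes G)$. Its truncation is $M$, and its relative tangent complex at $E$ has cohomology $\Ext^1(E,E)$, $\Ext^2(E,E)$, $\Ext^3(E,E)=\CC$ in degrees $0,1,2$. Let $\cE$ be the universal complex. Let $\DR$ be the Hodge-completed de Rham complex of $\bM$ over $S$, with Hodge filtration $\Fil$. By \cite[Theorems 2.5 and 2.12]{PTVV}, the class
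$$
\omega=\int_{X/S}\ch_2(\cE)\cup\Omega\ \in\ H^1(M,\Fil^2\DR)
$$
is a closed two-form of degree $-1$ which induces Serre duality between $\Ext^1$ and $\Ext^2$, up to a constant.

Pass to the analytic topology over $D$. The class $\ch_2(\cE)$ comes from de Rham cohomology over $\CC$, which is singular cohomology \cite{Bh, Ha}. Decompose it by the K\"unneth formula. Integration along $X$ is $\DR$-linear and sees only the component in $H^1(M)\otimes H^3(X_s)$. Since $H^1(X_s,\QQ)=0$, this component is a fixed multiple of $\rho$. So $\omega$ and $\varpi(\rho)\in H^1(M,\cO(D))$ have the same image in $H^1(M,\DR)$, where $\cO(D)$ denotes the constant sheaf.

The pair $(\omega,\varpi(\rho))$ therefore lifts to $H^0$ of $\Cone(\cO(D)\to\DR/\Fil^2)$. Concretely, on an open cover of $M$ we obtain classes $\sigma_i\in H^0(\DR/\Fil^2)$ with coboundary $\omega$, whose differences are $\varpi(\rho_{ij})$ for a \v{C}ech cocycle representing $\rho$. We absorb signs in $\kappa$.

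Near a point $x$, present $\bM$ by a dg algebra $\cO_\cU[y_1,\dots,y_r,w]$ which is minimal at $x$, with $y_l$ of degree $-1$ and $w$ of degree $-2$. Here $\cU\to D$ is a submersion of relative dimension $r=\dim\Ext^1=\dim\Ext^2$. The differentials $e_l\in\cO_\cU$ of the $y_l$ generate the ideal $I$ of $M$. A class $\sigma_i$ is represented by a function $F$ and a one-form $\varphi$ of degree $-1$. After subtracting the boundary of an element $\sum g_ly_l$, we may assume that $\varphi$ has no terms in $dy_l$. Then
$$
\varphi=\sum y_l\varphi_l,\qquad dF=\pm\sum e_l\varphi_l,\qquad\varphi_l\in\Omega^1_{\cU/D},
$$
where the second equation is the cocycle condition. At $x$, the two-form underlying $\omega$ is $\sum dy_l\wedge\varphi_l$. By Serre duality, the $\varphi_l$ form a frame near $x$. So the derivatives of $F$ generate $I$, and $(\cU,F)$ is a chart.

Suppose that two representatives of this form differ by a boundary whose function part comes from $\sum g_ly_l$. Comparing the coefficients of $dy_l$ shows that $(g_l)$ is congruent modulo $I$ to a relation among the $e_l$. So the two functions differ by $\sum g_le_l\in I^2$. The same comparison applies after pullback along a change of presentation, because the $e_l$ lie in $I$ and so the terms in $dy_l$ that could arise contribute only to $I^2$. Thus charts coming from the same class $\sigma_i$ are compatible, and we obtain the atlas of Definition~\ref{def:family}.

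On a single fiber, a local class with coboundary $\omega$ is unique up to a constant, by the Poincar\'e lemma. The d-critical structure of \cite[Theorem 6.6]{BBJ} and \cite[Theorem 3.18]{BBBJ} is defined from such a class by the same formula $F+I^2$. Finally, the frame $\varphi_l$ identifies $\det\RHom(E,E)$ with $K_{\cU/D}^{\otimes2}$ on $M^\red$, holomorphically in $s$. On each fiber this is the identification in those theorems, so these local isomorphisms glue.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:cy} and~\ref{thm:gv}]
Theorem~\ref{thm:cy} follows from Proposition~\ref{p:moduli} and Theorem~\ref{thm:intro}.

For Theorem~\ref{thm:gv}, apply Theorem~\ref{thm:main} to the map to the relative Chow variety. We must check that $\rho$ vanishes on the fiber $M_\gamma$ over a cycle $\gamma$ in $X_s$. There the universal sheaf is supported on $M_\gamma\times|\gamma|$, so its Chern character lifts to $H^*(M_\gamma)\otimes H^*_{|\gamma|}(X_s)$. Since $|\gamma|$ has complex codimension two, $H^3_{|\gamma|}(X_s)=0$. So $\rho|_{M_\gamma}$ is torsion, and hence zero, because $H^1(M_\gamma,\Lambda)$ is torsion-free.
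\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cy}]
(1) The cohomology of $\phi_{M_s}$ twisted by the universal $k[\Lambda]$-local system is computed by a perfect complex of $k[\Lambda]$-modules. Its generic fiber gives the numbers $b_j$, and its fiber at the trivial character gives the untwisted cohomology. The inequality is semicontinuity.

(2) The class $\rho|_{M_s}$ defines a morphism of mixed Hodge structures
$$
H_1(M_s,\QQ)\longrightarrow H^3(X_s,\QQ)(2).
$$
The target is pure of weight $-1$, so the image has types $(-1,0)$ and $(0,-1)$. Under the hypothesis the image is zero. Hence $\rho|_{M_s}=0$, and $\ell$ is trivial on $M_s$.

(3) A perverse sheaf on a compact space of complex dimension $d$ has cohomology only in degrees $[-d,d]$.
\end{proof}

\end{document}
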